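# The Φ⁴ field on every quantum torus of dimension two or three, as a limit of matrix models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fuzzy tori converge to quantum tori as quantum metric spaces. A stated motivation for that theorem was to construct quantum field theories on quantum spaces from matrix models. We carry out this construction. In dimensions two and three, at every positive coupling and along every convergent sequence of fuzzy tori, explicitly renormalized quartic matrix models converge to a non-Gaussian Euclidean field on the quantum torus. The limit is independent of the approximating sequence. It depends continuously on the deformation parameter θ, and it determines θ up to sign and integer shifts. For almost every θ, two scalar counterterms suffice.

## 1. Introduction

### 1.1 Previous results

Latrémolière [L1] proved that fuzzy tori converge to quantum tori in Rieffel's quantum Gromov–Hausdorff distance [R]. His opening paragraph proposes such approximations as "tools to construct quantum field theory over quantum spaces", in the sense of Glimm and Jaffe [GJ]. The geometric convergence has since been extended to spectral triples [L2, L3]. These results do not control functional integrals, whose typical fields are distributions and whose actions need infinite renormalization.

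The relevant field-theoretic results are the following.

* On the ordinary torus, the Φ⁴₂ and Φ⁴₃ measures go back to Nelson, Glimm–Jaffe and Feldman; see [GJ]. Barashkov and Gubinelli [BG] gave a variational construction.
* Noncommutativity brings a new difficulty, ultraviolet/infrared mixing [MVS]. On quantum tori, D'Ascanio, Pisani and Vassilevich [DPV] studied it perturbatively. They proposed a double-trace counterterm and concluded that the two-dimensional model with Diophantine θ is "likely renormalizable". They also found that their two-point function depends wildly on θ. A three-dimensional fuzzy model was simulated in [BHN].
* The Grosse–Wulkenhaar model avoids the mixing by adding a harmonic potential on Moyal space. It has been constructed in two dimensions [W, SWW]. For its four-dimensional planar sector see [GW].

To my knowledge, no interacting field measure has previously been constructed on an irrational quantum torus of any dimension.

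### 1.2 The models

Fix $d\in\{2,3\}$ and $\lambda>0$. For a real antisymmetric $d\times d$ matrix $\theta$, the quantum torus $\mathcal A_\theta$ is generated by unitaries $U_p$, $p\in\mathbb Z^d$. Its product and trace are
$$U_pU_q=e^{i\pi p\cdot\theta q}U_{p+q},\qquad \tau(U_p)=\delta_{p,0}.$$
If $N_j\theta_{ij}\in2\mathbb Z$ for all $i,j$, the same formulas with $p\in\Gamma=\prod_j\mathbb Z/N_j\mathbb Z$ define a finite-dimensional C*-algebra, a *fuzzy torus*. A sequence of fuzzy tori $(\Gamma_n,\theta_n)$ *converges* to $\mathcal A_\theta$ if $\min_jN_j\to\infty$ and $\theta_n\to\theta$. This is the hypothesis used in [L1]. Every $\mathcal A_\theta$ is such a limit.

For $p\in\Gamma$, let $|p|$ be the least length of a representative, and let $\langle p\rangle=1+|p|$. The finite-difference Laplacian of the dual action and the free covariance have symbols
$$\omega(p)=\sum_j\frac{N_j^2}{\pi^2}\sin^2\frac{\pi p_j}{N_j},\qquad C(p)=\frac1{1+\omega(p)}.$$
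Let $v(k_1,\dots,k_4)$ be the average of $\tau(U_{k_1}\cdots U_{k_4})$ over all orderings of the factors. It is real, even and symmetric, and $|v|\le1$. Put
$$t_1(p)=\sum_a v(p,-p,a,-a)C(a),$$
$$t_2(p)=\sum_{a,b}v(p,a,b,-p-a-b)^2\,C(a)C(b)C(a+b).$$
These functions depend on $p$ only through $\theta p$ modulo $\mathbb Z^d$ (see §7). For $\theta=0$ they are the usual one- and two-loop mass counterterms.

For a self-adjoint element $\varphi=\sum\varphi_pU_p$ of the fuzzy torus, define
$$S(\varphi)=\frac12\sum_p\big(1+\omega-3\lambda t_1+6\lambda^2t_2+m\big)(p)\,|\varphi_p|^2+\frac\lambda4\tau(\varphi^4).\tag{1}$$
Here $m$ is a finite renormalization. A sequence of real even functions $m_n$ on $\Gamma_n$ is *admissible* if $m_n(p)$ converges for each $p\in\mathbb Z^d$ and
$$\sup_n\sum_{p\in\Gamma_n}m_n(p)^2\langle p\rangle^{\varepsilon-4}<\infty\quad\text{for some }\varepsilon>0.$$
Constants are admissible. So is any pointwise convergent sequence that is uniformly $O(\log2\langle p\rangle)$.

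Let $\mu_n$ be the probability measure proportional to $e^{-S(\varphi)}d\varphi$ on the $n$-th fuzzy torus. Write $\|a\|_{H^r}^2=\sum\langle p\rangle^{2r}|a_p|^2$. We regard $\varphi$ as a Fourier series on $\mathbb Z^d$ by keeping the coefficients with all $|p_j|<N_j/2$.

### 1.3 Results

**Theorem A (construction).** *Let a sequence of fuzzy tori converge to $\mathcal A_\theta$, and let $m_n\to m$ be admissible. Then $\mu_n$ converges weakly in $H^{-r}$, for every $r>1/2$, to a probability measure $\mu_{\theta,m}$ that depends only on $\theta,\lambda,m$. Moreover,*
$$\int e^{-f}d\mu_n\to\int e^{-f}d\mu_{\theta,m}<\infty$$
*for every Lipschitz function $f$ on $H^{-r}$, and all correlation functions converge. For constant $m$, the measure and its correlation functions are continuous in $\theta$.*

There is no arithmetic condition on $\theta$, no smallness condition on $\lambda$, and no passage to a subsequence. For constant $m$, the measure $\mu_{0,m}$ is the classical $\Phi^4_d$ measure, since $\theta_n=0$ gives its lattice approximation. Taking instead $d=2$, $N_1=N_2=N$ odd and $\theta_{12}=2/N$ exhibits $\Phi^4_2$ as a limit of Hermitian $N\times N$ matrix models.

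**Theorem B (the field determines the torus).** *For every self-adjoint trigonometric polynomial $h\in\mathcal A_\theta$,*
$$\lim_{t\to\infty}t^{-4/3}\log\int e^{t\,\tau(h\varphi)}\,d\mu_{\theta,m}=\tfrac34\lambda^{-1/3}\,\tau(|h|^{4/3}).$$
*Hence $\tau(h\varphi)$ is non-Gaussian whenever $h\ne0$. If $\mu_{\theta,m}=\mu_{\theta',m'}$, then $\theta'\equiv\pm\theta$ modulo integer matrices.*

For the last theorem, let $2\le d_0\le d$ and suppose $\theta$ vanishes outside its upper-left $d_0\times d_0$ block. The case $(d_0,d)=(2,3)$ has a commutative time direction, as in [BHN]. Let $p'$ denote the first $d_0$ coordinates of $p$, and let $\|x\|_{\mathbb T}=\operatorname{dist}(x,\mathbb Z^d)$. Assume
$$\|\theta p\|_{\mathbb T}\ge c|p'|^{-\gamma}\quad(p'\neq0),\tag{2}$$
where $\gamma>0$ is arbitrary if $d=2$, and $0<\gamma<3/2$ if $d=3$. Almost every such $\theta$ satisfies (2); see §7.

Take fuzzy tori with all $N_j=N\to\infty$, with $\theta_n$ supported in the same block, and with $|\theta_n-\theta|=O(N^{-\nu})$. Here $\nu=2$ if $d_0=2$, and $\nu=4/3$ if $d_0=3$. Such sequences exist by Dirichlet's theorem. Put
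$$\alpha_N=\sum_aC(a),\qquad\beta_N=\sum_{a,b}C(a)C(b)C(a+b).$$

**Theorem C (two counterterms suffice).** *Under these hypotheses, for all $a_0,a_1\in\mathbb R$, the actions*
$$\frac12\sum_p\big(1+\omega(p)+a_0-2\lambda\alpha_N+\lambda^2\beta_N\big)|\varphi_p|^2+\frac12\big(a_1-\lambda\alpha_N+2\lambda^2\beta_N\big)\sum_{p'=0}|\varphi_p|^2+\frac\lambda4\tau(\varphi^4)$$
*have the form (1) with admissible $m_n$. Thus Theorems A and B apply to them.*

When $d_0=d$, the second sum is $\tau(\varphi)^2$. So Theorem C confirms the two-dimensional prediction of [DPV] for irrational Diophantine θ nonperturbatively, and extends it to dimension three.

All results concern compact tori; we take no infinite-volume limit. In dimension four, the commutative lattice models have only Gaussian scaling limits [AD].

### 1.4 Method

We use the variational method of [BG], including its idea of shifting the drift by a cubic term and a paraproduct. Its estimates rest on pointwise products of functions, which are not available here.

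Instead we reveal the Fourier modes one at a time. The paraproduct becomes a strictly triangular random matrix, and an exact identity replaces the commutator estimates. The stochastic bounds use only the absolute values of the vertices, so they are uniform in $\theta$.

Treating nonlinear terms as random operators is in the spirit of [DNY, SWW]. We compare different algebras through Fejér kernels, as in [R, L1]. Detecting non-Gaussianity through tails follows [HS].

## 2. Notation and tools

Fix a convergent sequence and an admissible $(m_n)$. We usually omit $n$. **Implicit constants never depend on $n$.**

Let $\mathcal H$ be the self-adjoint part of the fuzzy torus. Functions on $\Gamma$ act on it as Fourier multipliers. Put $\langle a,b\rangle=\tau(ab)=\sum\overline{a_p}b_p$ and $\langle a,b\rangle_C=\langle a,C^{-1}b\rangle$. The norms $\|a\|_q=\tau(|a|^q)^{1/q}$ satisfy Hölder's inequality, and $\|a\|_\infty$ is the C*-norm. A norm without a subscript is the operator norm on $\ell^2(\Gamma)$.

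The letters $M,L$ range over $1,2,4,\dots$. Let $P_M$ project onto $S_M=\{M\le\langle p\rangle<2M\}$. We have
$$\#\{\langle p\rangle\le M\}\lesssim M^3,\qquad C(p)\asymp\langle p\rangle^{-2},\qquad|C(p+e_j)-C(p)|\lesssim\langle p\rangle^{-3}.$$
With $C_M=C\,1_{\langle\cdot\rangle\le4M}$, dyadic summation gives
$$\sum C_M\lesssim M,\qquad C*C(p)\lesssim\langle p\rangle^{-1},\qquad C_M^{*j}\lesssim M^{j-3}\log2M\quad(j\ge3).\tag{3}$$
Young's inequality applied to the coefficients of $a^*a$, followed by Hölder's inequality, gives
$$\|a\|_2\le\|a\|_4\le\|(a_p)\|_{\ell^{4/3}}\lesssim\|a\|_{H^s}\qquad(s>3/4).\tag{4}$$

**Fejér multipliers.** For an integer $R\ge1$, let $\Lambda$ be the image of $\{0,\dots,R-1\}^d$ in $\Gamma$. Put $\Phi_R(p)=\#(\Lambda\cap(\Lambda+p))/\#\Lambda$. Then $0\le\Phi_R\le1$, its support lies in $\{|p|<2R\}$, and $1-\Phi_R(p)\lesssim|p|/R$. It is positive definite with $\Phi_R(0)=1$, so it acts as an average of the trace-preserving automorphisms of the dual action. It therefore contracts every $\|\cdot\|_q$.

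**Ordering the modes.** Enumerate the classes $\{p,-p\}$ of $\mathbb Z^d$ by nondecreasing $|p|$, choosing a representative of each. Do the same in each $\Gamma$, agreeing with this choice on $\{|p|<\frac12\min N_j\}$. Write $p\prec k$ if the class of $p$ strictly precedes that of $k$. Write $p\preceq k$ if $p\prec k$ or $p=\pm k$.

If $p$ represents the $i$-th class, define $\iota_i:\mathbb R^2=\mathbb C\to\mathcal H$ by $\iota_i(z)=(zU_p+\bar zU_{-p})/\sqrt2$. When $p=-p$, use $\iota_i(z)=(\operatorname{Re}z)U_p$ instead. Take one planar Brownian motion $B$, with filtration $(\mathcal F_t)$, for all $n$. For a drift $u$, set
$$X=\sum_iC^{1/2}\iota_i(B_i-B_{i-1}),\qquad I(u)=\sum_iC^{1/2}\iota_i\int_{i-1}^iu\,dt,\qquad[u]^2=\int|u|^2dt.$$
Then $X$ is Gaussian with $\mathbb EX_p\overline{X_q}=\delta_{pq}C(p)$, and $\|I(u)\|_C\le[u]$.

A *control* is a progressively measurable $u$ with $\mathbb E([u]^2+\|I(u)\|_2^4)<\infty$. A random $g\in\mathcal H$ is *adapted* if its coefficients in the $i$-th class are $\mathcal F_i$-measurable for every $i$. It is *predictable* if they are $\mathcal F_{i-1}$-measurable. Each $I(u)$ is adapted. For predictable $g$, let $g^\sharp$ be the drift equal to $\iota_i^*C^{-1/2}g$ on $(i-1,i]$. Then
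$$I(g^\sharp)=g,\qquad[u+g^\sharp]^2=[u]^2+2\langle I(u),g\rangle_C+\|g\|_C^2.\tag{5}$$

We use the following finite-dimensional case of the Boué–Dupuis formula [BD, Ü]. Suppose $V:\mathcal H\to\mathbb R$ is continuous, has polynomial growth, and satisfies $V\ge c\|\cdot\|_2^4-c'$ with $c>0$. Then
$$-\log\mathbb Ee^{-V(X)}=\inf_{u\text{ control}}\mathbb E\big(V(X+I(u))+\tfrac12[u]^2\big).\tag{6}$$

**Random bounds.** The letter $Q$ denotes a nonnegative function of $X$ whose moments are all bounded uniformly in $n$. It may change from line to line, and it never depends on a control. We write $\xi_M=O_*(M^a)$ if
$$\|\xi_M\|_{L^q(\Omega)}\lesssim_{q,\varepsilon}M^{a+\varepsilon}\quad\text{for all }q<\infty,\ \varepsilon>0.$$
Thus $\sum_MO_*(M^{-c})\le Q$ for $c>0$. For Hilbert-space-valued Gaussian polynomials of bounded degree it suffices to check $q=2$, by hypercontractivity.

## 3. An exact variational identity

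Using Wick products, define
$$\mathbf F_k=\lambda\sum_{a+b+c=k}v(-k,a,b,c)\,{:}X_aX_bX_c{:},$$
$$\mathbf W(k,p)=3\lambda\sum_{a+b=k-p}v(-k,p,a,b)\,{:}X_aX_b{:}.$$
For $k$ in the $i$-th class, let $\mathbb E_k$ and $\mathbb E_k^-$ be conditional expectation given $\mathcal F_i$ and $\mathcal F_{i-1}$. They keep exactly the Wick monomials whose indices are all $\preceq k$, respectively all $\prec k$. Put
$$F_k=\mathbb E_k^-\mathbf F_k,\qquad F^\circ_k=(\mathbb E_k-\mathbb E_k^-)\mathbf F_k,$$
$$W(k,p)=1_{p\prec k}\,\mathbb E_k^-\mathbf W(k,p),\qquad W^\circ(k,p)=1_{p\prec k}(\mathbb E_k-\mathbb E_k^-)\mathbf W(k,p),$$
$$W^=(k,p)=1_{p=\pm k}\,\mathbb E_k\mathbf W(k,p).$$
These vectors lie in $\mathcal H$, and these matrices preserve $\mathcal H$. Finally, let
$$Y=CF,\qquad A=CW,\qquad\sigma(p)=\sum_kC(k)\,\mathbb E|W(k,p)|^2.$$
The vector $Y$ is predictable, and $A$ maps adapted vectors to predictable ones.

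**Lemma 1.** *The sequence $\tilde m=m+6\lambda^2t_2-\sigma$ is admissible.*

*Proof.* Let $\hat t(p)=\sum_{a+b+c=-p}v(p,a,b,c)^2C(a)C(b)C(c)$. By Wick's theorem, $\sigma(p)$ is $18\lambda^2$ times the part of this sum with $p,a,b\prec c$. By symmetry, $\hat t-\sigma/(6\lambda^2)$ consists of the terms in which $a,b,c\preceq p$, or in which two of $a,b,c$ tie for the last place. The first kind contributes $O(\log2\langle p\rangle)$ by (3). The second contributes $O(\sum C^2)=O(1)$.

Next,
$$|\hat t(p)-t_2(p)|\le\sum_qC*C(q)\,|C(q+p)-C(q)|.$$
The region $|q|<2|p|$ contributes $O(\log2\langle p\rangle)$. Elsewhere the summand is $O(|p|\langle q\rangle^{-4})$, which sums to $O(1)$.

For fixed $p$, all these sums have uniformly small tails and converge termwise as $n\to\infty$. ∎

Fix $\delta\in(0,1/16]$ with $\sum\tilde m(p)^2\langle p\rangle^{8\delta-4}\lesssim1$, and set $s=1-2\delta\ge7/8$.

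To a control $u$ we attach
$$Z=I(u),\qquad K=Z+Y,\qquad\ell=u+(Y+AZ)^\sharp,\qquad\mathcal E=\tfrac\lambda4\|K\|_4^4+\tfrac12[\ell]^2.$$
Note that $I(\ell)=K+AZ$. For any $K\in\mathcal H$, with $Z=K-Y$, define
$$\begin{aligned}\mathcal R(K)={}&\langle K,\;F^\circ-(W^*Y-\sigma X)+\tilde m(X-Y)\rangle+\langle K,W^\circ Z\rangle+\tfrac12\langle K,\tilde mK\rangle\\&+\tfrac12\langle Z,W^=Z\rangle-\tfrac12\langle Z,(W^*CW-\sigma)Z\rangle+\lambda\tau(XZ^3)+\tfrac\lambda4\tau(Z^4-K^4).\end{aligned}$$
This is a random polynomial of degree at most three in $K$.

**Proposition 2.** *For Lipschitz $f$, we have $-\log\int e^{-f}d\mu_n=\mathcal J_n(f)-\mathcal J_n(0)$, where*
$$\mathcal J_n(f)=\inf_u\mathbb E\big(f(X-Y+K)+\mathcal R(K)+\mathcal E\big).$$

*Proof.* Let $V_0(\varphi)=\frac\lambda4\tau(\varphi^4)-\frac{3\lambda}2\langle\varphi,t_1\varphi\rangle$. Apply (6) to
$$V(\varphi)=f(\varphi)+S(\varphi)-\tfrac12\|\varphi\|_C^2=f(\varphi)+V_0(\varphi)+\tfrac12\langle\varphi,(\sigma+\tilde m)\varphi\rangle.$$
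Write $\simeq$ for equality of expectations up to a finite constant independent of $u$ and $f$. Taylor's formula gives
$$V_0(X+Z)=V_0(X)+\langle Z,\mathbf F\rangle+\tfrac12\langle Z,\mathbf WZ\rangle+\lambda\tau(XZ^3)+\tfrac\lambda4\tau(Z^4).$$

Since $Z$ is adapted, we may condition $\mathbf F_k$ at $k$, and $\mathbf W(k,p)$ at the later of $k,p$. The matrix $\mathbf W$ is Hermitian, so its two triangular halves contribute equally. Also $\mathbb E\langle Y,F^\circ\rangle=\mathbb E\langle Y,W^\circ Z\rangle=0$, as one sees by applying $\mathbb E_k^-$ to the $k$-th summand. Hence
$$\langle Z,\mathbf F\rangle+\tfrac12\langle Z,\mathbf WZ\rangle\simeq\langle Z,Y+AZ\rangle_C+\langle K,F^\circ+W^\circ Z\rangle+\tfrac12\langle Z,W^=Z\rangle.$$
By (5),
$$\tfrac12[u]^2+\langle Z,Y+AZ\rangle_C=\tfrac12[\ell]^2-\tfrac12\|Y+AZ\|_C^2.$$
Expanding the squares, and putting $Z=K-Y$ in the linear term, we get
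$$\tfrac12\langle X+Z,\sigma(X+Z)\rangle-\tfrac12\|Y+AZ\|_C^2\simeq-\langle K,W^*Y-\sigma X\rangle-\tfrac12\langle Z,(W^*CW-\sigma)Z\rangle.$$
Finally, expand the $\tilde m$ term using $X+Z=(X-Y)+K$. The discarded constants cancel when the measure is normalized. ∎

## 4. Stochastic estimates

A *$j$-sum of momentum $p$ at scale $M$* is an expression
$$\sum_{a_1+\dots+a_j=p}w(a_1,\dots,a_j)X_{a_1}\cdots X_{a_j},$$
where $w$ is deterministic, $|w|\lesssim1$, and $w=0$ unless all $\langle a_i\rangle\le4M$. Fixed disjoint groups of the factors may be Wick ordered.

**Lemma 3.** *At scale $M$ the following hold.*

1. *The component of a $j$-sum of momentum $p$ in the $i$-th Wiener chaos, $i\geq1$, has second moment $\lesssim M^{j-i}C_M^{*i}(p)$.*
2. *Let $T(k,p)$, for $\langle k\rangle,\langle p\rangle\le4M$, be $j$-sums of momentum $k-p$. Then $\|T\|=O_*(M^{j/2})$.*
3. *Let $T=\sum T_pU_p$, where $T_p$ is a $j$-sum of momentum $p$. Then $\|T\|_\infty=O_*(M^{j/2})$.*

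*Proof.* In Wick's theorem, each contracted pair carries one momentum. Summing over it costs at most $\sum C_M\lesssim M$.

(1) The component has $(j-i)/2$ contractions. It is therefore a fully Wick-ordered sum of degree $i$ with coefficients $O(M^{(j-i)/2})$. The bound follows from the chaos isometry.

(2) In $\operatorname{Tr}(TT^*)^q$, all matrix indices are determined by the first index and the momenta of the $2qj$ Gaussian factors. So $\mathbb E\|T\|^{2q}\le\mathbb E\operatorname{Tr}(TT^*)^q\lesssim_qM^{3+qj}$. Take $q$ large.

(3) The element $(TT^*)^q$ has $O_q(M^3)$ nonzero Fourier coefficients. By Cauchy–Schwarz, $\|T\|_\infty^{4q}\lesssim_qM^3\tau((TT^*)^{2q})$. The expectation of the right side is $O_q(M^{3+2qj})$. ∎

Write $X_M=P_MX$, $Y_M=P_MY$ and $W_M=P_MW$. These involve only modes with $\langle a\rangle<2M$. Since $C\asymp M^{-2}$ on $S_M$, Lemma 3 gives
$$\|X_M\|_\infty=O_*(M^{1/2}),\quad\|Y_M\|_\infty=O_*(M^{-1/2}),\quad\|W_M\|=O_*(M),\quad\|P_MA\|=O_*(M^{-1}).\tag{7}$$
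In particular, for $r>1/2$,
$$\|X\|_{H^{-r}}+\|Y\|_\infty+\|Y\|_{H^{1/4}}+\|A\|_{H^0\to H^{1-\delta}}\le Q.\tag{8}$$

**Lemma 4.** *Let $b_M$ be random bilinear or sesquilinear forms of norm $O_*(1)$ on $\ell^2\times\ell^2$. Suppose $b_M(U_p,U_q)=O_*(M^{-1})$ uniformly for $\langle p\rangle,\langle q\rangle\le M^{1/10}$. Then the norm of $b_M$ on $H^{1/4}\times H^{1/4}$ is $O_*(M^{-1/40})$.*

*Proof.* The low-frequency block has Hilbert–Schmidt norm $O_*(M^{3/10-1})$. In each other block, one argument $a$ is supported in $\{\langle p\rangle>M^{1/10}\}$, so $\|a\|_2\le M^{-1/40}\|a\|_{H^{1/4}}$. ∎

**Proposition 5.** *For all $K\in\mathcal H$,*
$$|\mathcal R(K)|\le Q\big(1+\|K\|_{H^s}^2+\|K\|_{H^s}\|K\|_4^2\big).\tag{9}$$
*As $n\to\infty$, the following limits exist:*

* *$\mathcal R(K)$ converges in probability for each fixed self-adjoint trigonometric polynomial $K$;*
* *$X-Y$ converges in probability in $H^{-r}$, $r>1/2$;*
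* *each entry of $Y$ and of $A$ converges in every $L^q(\Omega)$, $q<\infty$.*

*Proof.* By (8), $\|Z\|_{H^{1/4}}\le\|K\|_{H^s}+Q$ and $\|Z\|_4\le\|K\|_4+Q$. We treat the terms of $\mathcal R$ in turn.

**(a) The term $W^*CW-\sigma$.** Let $\sigma_M(p)=\sum_{k\in S_M}C(k)\mathbb E|W(k,p)|^2$. The $(p,q)$ entry of $W_M^*CW_M$ is $M^{-2}$ times a 4-sum of momentum $p-q$. Its mean is $\delta_{pq}\sigma_M(p)$. By Lemma 3(1) and (3), its variance is $\lesssim M^{-4}(M^2+M\log2M)$. Also $\|W_M^*CW_M\|=O_*(1)$ by (7), and the same bound holds for the mean. Lemma 4 gives
$$|\langle Z,(W_M^*CW_M-\sigma_M)Z\rangle|\le O_*(M^{-1/40})\|Z\|_{H^{1/4}}^2.$$

**(b) The term $W^*Y-\sigma X$.** The coefficient $(W_M^*Y)_p=\sum_{k\in S_M}\overline{W(k,p)}C(k)F_k$ is $M^{-2}$ times a 5-sum. Its first chaos arises by contracting both factors of $\overline{W(k,p)}$ with factors of $F_k$. There are six ways to do this, so the first chaos equals
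$$18\lambda^2X_p\sum_{k\in S_M,\ p\prec k}C(k)\sum_{\substack{a+b=k-p\\a,b\prec k}}v(-k,p,a,b)^2C(a)C(b)=\sigma_M(p)X_p.$$
The third and fifth chaoses have second moment $\lesssim M^{-2}\log2M$, and they vanish unless $\langle p\rangle<2M$. Thus
$$\|W_M^*Y-\sigma_MX\|_{H^{-s}}=O_*(M^{1/2-s}).$$

**(c) The terms $F^\circ$, $W^\circ$ and $W^=$.** Every monomial of $F^\circ_k$ or $W^\circ(k,p)$ contains $X_{\pm k}$. Therefore
$$\mathbb E|F_k^\circ|^2\lesssim C(k),\qquad\mathbb E|W^\circ(k,p)|^2\lesssim C(k)\big(C(p)+C(2k-p)\big).$$
The first bound gives $\|P_MF^\circ\|_{H^{-s}}=O_*(M^{1/2-s})$. For the second, note that for $k\in S_M$,
$$\sum_{\langle p\rangle<2M}\langle p\rangle^{-1/2}\big(C(p)+C(2k-p)\big)\lesssim M^{1/2}.$$
So $P_MW^\circ:H^{1/4}\to H^{-s}$ has Hilbert–Schmidt norm $O_*(M^{3/4-s})$.

The matrix $P_MW^=$ is block diagonal on $S_M$, with $O(M^3)$ blocks of size at most two. Its entries have bounded moments, by (3). Its norm is therefore $O_*(1)$, and $|\langle Z,P_MW^=Z\rangle|\le O_*(M^{-1/2})\|Z\|_{H^{1/4}}^2$.

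**(d) The $\tilde m$ terms.** We have $|\tilde m(p)|\lesssim\langle p\rangle^{2s}$, so $|\langle K,\tilde mK\rangle|\lesssim\|K\|_{H^s}^2$. Since $\mathbb E|X_p-Y_p|^2\lesssim\langle p\rangle^{-2}$, we also have $\|P_M\tilde m(X-Y)\|_{H^{-s}}=O_*(M^{-2\delta})$.

**(e) The quartic difference.** Each monomial of $\tau((K-Y)^4-K^4)$ contains a factor $Y$. By Hölder's inequality and (8), the total is at most $Q(1+\|K\|_2^2+\|K\|_2\|K\|_4^2)$.

**(f) The term $\tau(XZ^3)$.** For $M<8$, use $|\tau(X_MZ^3)|\le Q\|Z\|_2\|Z\|_4^2$.

For $M\ge8$, let $\Phi=\Phi_{M/8}$. The frequencies of $(\Phi Z)^3$ have length less than $3M/4$, so $\tau(X_M(\Phi Z)^3)=0$. Moreover,
$$Z^3-(\Phi Z)^3=DZ^2+(\Phi Z)DZ+(\Phi Z)^2D,$$
where $D=(1-\Phi)K-Y^M$ and $Y^M=(1-\Phi)Y$. The part $(1-\Phi)K$ of $D$ contributes at most
$$3\|X_M\|_\infty\|(1-\Phi)K\|_2\|Z\|_4^2\le O_*(M^{1/2-s})\|K\|_{H^s}\|Z\|_4^2.$$

The part $Y^M$ contributes the three bilinear forms
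$$\tau(X_MY^Mab),\qquad\tau(X_MaY^Mb),\qquad\tau(X_MabY^M),$$
evaluated at $a,b\in\{Z,\Phi Z\}$. We check the hypotheses of Lemma 4 for these forms.

For $L<M$, Lemma 3(3) gives $\|(1-\Phi)Y_L\|_\infty=M^{-1}O_*(L^{1/2})$. For $L\ge M$, this norm is at most $2\|Y_L\|_\infty$. Summing over $L$ gives $\|Y^M\|_\infty=O_*(M^{-1/2})$. So the forms have norm $O_*(1)$ on $\ell^2\times\ell^2$.

At $(U_p,U_q)$, with $\langle p\rangle,\langle q\rangle\le M^{1/10}$, each form equals $\sum_{k\in S_M}\zeta_kX_kY_{-k-p-q}$ with deterministic $|\zeta_k|\le1$. Here $M/2\le\langle k+p+q\rangle\le4M$, so the expression is $M^{-2}$ times a 4-sum. Its mean vanishes, because $X$ and $Y$ lie in different chaoses. As in (a), it is $O_*(M^{-1})$.

By Lemma 4, the three forms contribute at most $O_*(M^{-1/40})\|Z\|_{H^{1/4}}^2$.

Summing over $M$ and using (4) proves (9).

**Convergence.** For fixed $K$, every dyadic series above has tails that are small in probability, uniformly in $n$. So does $Y=\sum Y_L$ in $\|\cdot\|_\infty$, and so does $X=\sum X_M$ in $H^{-r}$. After truncating these series, we are left with polynomials in finitely many increments of $B$. Their coefficients converge, because $C$, $\tilde m$ and the structure constants of the algebra converge pointwise. The entries of $Y$ and $A$ are already polynomials of this kind. ∎

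## 5. Proof of Theorem A

Fix $r>1/2$ and a Lipschitz function $f$ on $H^{-r}$. Put
$$G(K)=f(X-Y+K)+\mathcal R(K),\qquad\mathcal N(K)=\|K\|_{H^{1-\delta}}^2+\|K\|_4^4.$$

### 5.1 The lower bound

Let $x=s/(1-\delta)<1$. Interpolation between $H^0$ and $H^{1-\delta}$, followed by (9), gives
$$\|K\|_{H^s}\le\mathcal N(K)^{(1+x)/4},\qquad|G(K)|\le Q\,(1+\mathcal N(K))^{(3+x)/4}.\tag{10}$$
For a control we have $K=I(\ell)-AZ$. By (8), $\|K\|_{H^{1-\delta}}\lesssim[\ell]+Q(1+\|K\|_2)$. Young's inequality now yields, for each $\varepsilon>0$,
$$\mathcal N(K)\lesssim\mathcal E+Q,\qquad|G(K)|\le\varepsilon\mathcal E+Q_\varepsilon.\tag{11}$$
In particular, $\mathcal J_n(f)$ is bounded below uniformly in $n$.

By (4) and (9), the cubic polynomial $\mathcal R$ is bounded by $Q$ on the unit ball of $H^s$. Polarization then gives
$$|G(K_1)-G(K_2)|\le Q\,(1+\|K_1\|_{H^s}+\|K_2\|_{H^s})^2\,\|K_1-K_2\|_{H^s}.\tag{12}$$

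### 5.2 Controls with approximately prescribed $K$

**Lemma 6.** *There is $R_0$, independent of $n$, with the following property. Let $R\ge R_0$, let $w$ be a control, and put $\kappa=I(w)$. Then there is a control $u$ for which*
$$\|Z\|_2\le2(\|\kappa\|_2+\|Y\|_2),\qquad\|K-\kappa\|_{H^{1-\delta}}\lesssim R^{-\delta/2}\|Z\|_2,$$
$$\ell=w+(\Phi_RAZ)^\sharp+\rho,\qquad[\rho]\le QR^{-1}\|Z\|_2.$$

*Proof.* We first truncate $A$ in a predictable way. For $k\in S_M$, keep row $k$ if the submatrix formed by the rows $k'\in S_M$ with $k'\preceq k$ has norm at most $M^{\delta/2-1}$. Otherwise replace row $k$ by zero. Call the result $\tilde A$.

The rows of $\tilde A$ are predictable. In each shell the kept rows form an initial segment, so $\|P_M\tilde A\|\le M^{\delta/2-1}$. No row in $S_M$ is removed unless $\|P_MA\|>M^{\delta/2-1}$. So for a large fixed $j$, (7) gives
$$\|P_M(A-\tilde A)\|\le\|P_MA\|\big(M^{1-\delta/2}\|P_MA\|\big)^j=O_*(M^{-3}).$$

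The operator $T=(1-\Phi_R)\tilde A$ satisfies the deterministic bound
$$\|T\|_{H^0\to H^{1-\delta}}\lesssim\sum_M\min(1,M/R)\,M^{-\delta/2}\lesssim R^{-\delta/2}.$$
Choose $R_0$ so that $\|T\|\le1/2$, and put $Z=(1+T)^{-1}(\kappa-Y)$. Since $T$ is strictly triangular, induction over the classes shows that $Z$ is adapted and $TZ$ is predictable.

Then $u=w-(Y+TZ)^\sharp$ is a control with $I(u)=Z$ and $K=\kappa-TZ$. This gives the first two bounds. Finally, $\ell=w+((A-T)Z)^\sharp$, so $\rho=((1-\Phi_R)(A-\tilde A)Z)^\sharp$. Hence
$$[\rho]\lesssim\sum_M\frac MR\cdot M\cdot O_*(M^{-3})\,\|Z\|_2\le QR^{-1}\|Z\|_2.\qquad∎$$

Summing (7) over $M\lesssim R$ also gives, for all $a$,
$$\|\Phi_RAa\|_C\le QR^{\delta/4}\|a\|_2.\tag{13}$$
Taking $w=0$ and $R=R_0$ in Lemma 6, and using (11) and (13), shows that $\mathcal J_n(f)$ is bounded above uniformly in $n$.

### 5.3 Comparison of two fuzzy tori

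We show that $\mathcal J_n(f)$ is a Cauchy sequence. In this subsection, primes mark objects on the fuzzy torus of index $n'$. Fix $R\ge R_0$. The symbol $o(1)$ refers to $n,n'\to\infty$ with $R$ fixed, and implicit constants do not depend on $R$. For large $n,n'$, the modes $|p|\le2R$ and their time intervals coincide on the two tori. Let $\Pi$ project onto these modes.

Choose a control $u$ within $1/R$ of the infimum $\mathcal J_n(f)$. By (11) and the upper bound,
$$\mathbb E\mathcal E+\mathbb E\mathcal N(K)\lesssim1.$$
Thus $\|K\|_2$ and $\|Z\|_2$ are bounded in $L^4(\Omega)$. By (10), $\|K\|_{H^s}$ is bounded in $L^q(\Omega)$ for $q=4/(1+x)>2$.

Put $\kappa=\Phi_RK$, viewed in both algebras. Then
$$\|K-\kappa\|_2\lesssim R^{-s}\|K\|_{H^s},\qquad\|K-\kappa\|_{H^s}\lesssim R^{-\delta}\|K\|_{H^{1-\delta}}.\tag{14}$$
Let $\psi=(C/C')^{1/2}\Phi_R$, so that $0\le\psi\le1+o(1)$. Let $\psi$ act on a drift by multiplying it by $\psi(p)$ during the time interval of $p$. The control
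$$w=\psi(u+Y^\sharp)=\psi\ell-(\Phi_RAZ)^{\sharp'}$$
satisfies $I'(w)=\kappa$.

Apply Lemma 6 to $w$ on the second torus, obtaining a control $u'$. Then $\|Z'\|_2$ is bounded in $L^4(\Omega)$, and
$$\|K'-\kappa\|_{H^{1-\delta}}\lesssim R^{-\delta/2}\|Z'\|_2.\tag{15}$$
We compare the three parts of the costs of $u$ and $u'$.

**The quartic part.** On the finite-dimensional range of $\Pi$, the structure constants of the two algebras differ by $o(1)$. Hence $\|\kappa\|_4'\le(1+o(1))\|\kappa\|_4$, with a deterministic $o(1)$. Also $\|\kappa\|_4\le\|K\|_4$. By (4) and (15),
$$\mathbb E\,\tau'(K'^4)\le\mathbb E\,\tau(K^4)+O(R^{-\delta/2})+o(1).$$
Together with (15), this also gives $\mathbb E\mathcal N'(K')\lesssim1$ for large $n,n'$.

**The drift part.** We have $\ell'=\psi\ell+(\Phi_R(A'Z'-AZ))^{\sharp'}+\rho'$. Since $A$ and $A'$ are triangular,
$$\Phi_R(A'Z'-AZ)=\Phi_R(A'-A)\Pi Z+\Phi_RA'\big(\Pi(K'-\kappa)+\Pi(\kappa-K)-\Pi(Y'-Y)\big).$$
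We estimate the norm $\|\cdot\|_{C'}$ of each term in $L^2(\Omega)$, using Hölder's inequality and the moment bounds above. The terms containing $A'-A$ or $Y'-Y$ are $o(1)$ by Proposition 5. The other two are $O(R^{-\delta/4})$ by (13)–(15). Also $\mathbb E[\rho']^2\lesssim R^{-2}$. Therefore
$$\mathbb E[\ell']^2\le\mathbb E[\ell]^2+O(R^{-\delta/4})+o(1).$$

**The remaining part.** Write
$$G(K)-G'(K')=\big(G(K)-G(\kappa)\big)+\big(G(\kappa)-G'(\kappa)\big)+\big(G'(\kappa)-G'(K')\big).$$
By (12), (14) and (15), the two outer brackets are bounded by $R^{-\delta/2}$ times a tight family of random variables.

The middle bracket tends to zero in probability for fixed $R$. Indeed, on the range of $\Pi$, the polynomial $\mathcal R$ is determined by its values at finitely many fixed points. So its coefficients converge in probability by Proposition 5, and $\kappa$ is tight. The $f$ terms are handled by the convergence of $X-Y$.

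By (10), $G(K)$ and $G'(K')$ are bounded in $L^q(\Omega)$ for some $q>1$, uniformly in $R$. Uniform integrability therefore gives
$$\lim_{R\to\infty}\limsup_{n,n'\to\infty}\mathbb E|G(K)-G'(K')|=0.$$

Adding the three comparisons and letting $R\to\infty$, we obtain $\limsup_{n,n'}(\mathcal J_{n'}(f)-\mathcal J_n(f))\le0$. Exchanging $n$ and $n'$ shows that the sequence is Cauchy.

### 5.4 Conclusion

By Proposition 2, $\int e^{-f}d\mu_n$ has a finite limit for every $r>1/2$ and every Lipschitz $f$ on $H^{-r}$. Taking $f=-\|\cdot\|_{H^{-r_0}}$ with $1/2<r_0<r$ gives tightness in $H^{-r}$, and uniform integrability of all polynomials. The integrals with bounded Lipschitz $f$ determine a measure, so $\mu_n$ converges. Applying the bound to $2f$ gives the uniform integrability needed to identify the limit for unbounded $f$.

Two sequences with the same limits $\theta$ and $m$ can be interlaced into one. So they give the same measure.

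Finally, let $m$ be constant and let $\theta^{(j)}\to\theta$. For each $j$, choose a fuzzy torus with $\min N_i\ge j$, whose parameter is within $1/j$ of $\theta^{(j)}$, and whose measure is within $1/j$ of $\mu_{\theta^{(j)},m}$ in the Prokhorov metric. These fuzzy tori converge to $\mathcal A_\theta$. Hence $\mu_{\theta^{(j)},m}\to\mu_{\theta,m}$. The same argument applies to each correlation function. ∎

## 6. Proof of Theorem B

Let $f_t=-t\langle h,\cdot\rangle$ with $t\ge1$, and write $\tau_n$ for the trace of the $n$-th fuzzy torus. Since $X$ and $Y$ are centered, $\mathbb Ef_t(X-Y+K)=-t\,\mathbb E\langle h,K\rangle$. By (11) with $f=0$, we have $|\mathcal R(K)|\le\varepsilon\mathcal E+Q_\varepsilon$.

Duality between $L^4$ and $L^{4/3}$ gives, in each of our algebras,
$$\sup_z\big(\tau(hz)-\tfrac\lambda4\tau(z^4)\big)=\tfrac34\lambda^{-1/3}\tau(|h|^{4/3}),\tag{16}$$
where $z$ ranges over self-adjoint trigonometric polynomials. Consequently
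$$-\mathcal J_n(f_t)\le\tfrac34((1-\varepsilon)\lambda)^{-1/3}\,t^{4/3}\,\tau_n(|h|^{4/3})+O_\varepsilon(1).$$
The moments $\tau_n(h^j)$ converge, and $\|h\|_\infty\le\sum|h_p|$ in every algebra. Thus $\tau_n(|h|^{4/3})\to\tau(|h|^{4/3})$. Since $\mathcal J_n(0)$ is bounded, this proves the upper bound in the theorem.

For the lower bound, fix $z$ and apply Lemma 6 with $w=(t^{1/3}z)^\sharp$. Then
$$\big(\mathbb E\|K-t^{1/3}z\|_4^4\big)^{1/4}\lesssim_zR^{-\delta/2}t^{1/3},\qquad\mathbb E[\ell]^2\lesssim_{z,R}t^{2/3}.$$
Therefore
$$-\mathcal J_n(f_t)\ge t^{4/3}\Big(\tau(hz)-(1+\varepsilon)\tfrac\lambda4\tau_n(z^4)-O_{h,z}(R^{-\delta/2})\Big)-O_{z,R,\varepsilon}(t^{2/3}).$$
Let $n\to\infty$, then $t\to\infty$, then $R\to\infty$ and $\varepsilon\to0$. Optimizing over $z$ by (16) proves the formula.

The logarithmic Laplace transform of a Gaussian variable is a polynomial, so it cannot grow like $t^{4/3}$. This proves non-Gaussianity.

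The formula shows that the measure determines the $L^{4/3}$ norm on self-adjoint trigonometric polynomials. By duality it determines $\tau(z^4)$, and by polarization it determines $v$. Direct computation gives
$$v(p,-p,q,-q)=\tfrac13\big(2+\cos(2\pi p\cdot\theta q)\big).\tag{17}$$
For $d\le3$, every element of $\bigwedge^2\mathbb Z^d$ has the form $p\wedge q$. Let $\chi$ be the character $p\wedge q\mapsto e^{2\pi ip\cdot\theta q}$, and define $\chi'$ likewise from $\theta'$. If the measures agree, then $\chi$ and $\chi'$ have equal real parts. So $\bigwedge^2\mathbb Z^d$ is the union of the subgroups $\{\chi'=\chi\}$ and $\{\chi'=\bar\chi\}$. A group is never the union of two proper subgroups, so $\theta'\equiv\pm\theta$. ∎

## 7. Proof of Theorem C

It suffices to show that the two sequences
$$3t_1-\alpha_N(2+1_{p'=0}),\qquad6t_2-\beta_N(1+2\cdot1_{p'=0})\tag{18}$$
are admissible. Write $e(x)=e^{2\pi ix}$. Let $R_*=c_0N^{\nu/(1+\gamma)}$ with $c_0$ small. By (2) and the rate of approximation,
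$$\|\theta_np\|_{\mathbb T}\gtrsim|p'|^{-\gamma}\qquad(0<|p'|\le R_*).\tag{19}$$
Treating $|p'|\le R_*$ and $|p'|>R_*$ separately, we obtain
$$\log\min\big(2N,\,2/\|\theta_np\|_{\mathbb T}\big)\lesssim\log2\langle p\rangle\qquad(p'\ne0).\tag{20}$$

### One loop

For $y\in N^{-1}\mathbb Z^d$, let $g_N(y)=\sum_kC(k)e(k\cdot y)$. By (17), the first sequence in (18) is $1_{p'\ne0}\,g_N(\theta_np)$.

Split $C$ by a smooth partition of unity into pieces supported where $1+\omega\asymp M^2$, with $M\lesssim N$. The piece at scale $M$ has second differences $O(M^{-4})$. Two summations by parts bound its contribution to $g_N(y)$ by $O(M^{d-2}(1+M\|y\|_{\mathbb T})^{-2})$. By dominated convergence, $g_N(\theta_np)$ converges whenever $p'\neq0$. Summing over $M$ also gives
$$|g_N(y)|\lesssim\begin{cases}\log\min(2N,2/\|y\|_{\mathbb T}),&d=2,\\ \min(N,1/\|y\|_{\mathbb T}),&d=3.\end{cases}$$
For $d=2$, admissibility follows from (20).

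Let $d=3$. After summing over the commutative coordinate, if there is one, we must bound
$$\sum_{p'\neq0}g_N(\theta_np)^2\,|p'|^{\varepsilon-d_0-1}.\tag{21}$$
Consider a set of points $p'$ of diameter at most $R\le R_*$. By (19), their images $\theta_np$ are $cR^{-\gamma}$-separated in $\mathbb R^{d_0}/\mathbb Z^{d_0}$. For $i\ge2$, the $i$-th closest image to the origin is therefore at distance $\gtrsim R^{-\gamma}i^{1/d_0}$. So all points except the closest contribute $O(R^{2\gamma+d_0-2}\log2R)$ to $\sum g_N^2$. The closest contributes $O(N^2)$.

For a ball centered at the origin, the closest point is $p'=0$, which is excluded from (21). So the scales $R\le R_*/2$ contribute $O(\sum_RR^{2\gamma-3+\varepsilon}\log2R)$, where $R$ is dyadic. This is bounded for small $\varepsilon$.

At a larger scale $R$, cover the ball by $O((R/R_*)^{d_0})$ sets of diameter $R_*$. Together these scales contribute
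$$\lesssim\big(N^2+R_*^{2\gamma+d_0-2}\log2R_*\big)R_*^{\varepsilon-d_0-1}.$$
This too is bounded for small $\varepsilon$, because $\gamma<3/2$ implies $(d_0+1)\nu/(1+\gamma)>2$.

### Two loops

Let $c=-p-a-b$. By cyclicity of the trace, $v(p,a,b,c)$ is the average of six phases, one for each ordering of $a,b,c$. So $v^2$ is the average of their 36 ratios. The relation $U_aU_b=e(a\cdot\theta_nb)U_bU_a$ sorts these ratios into three types.

* Six ratios equal $1$.
* Twelve compare orderings that differ by a rotation. They equal $e(\pm k\cdot\theta_np)$ with $k\in\{a,b,a+b\}$.
* Eighteen compare orderings that differ by a transposition. They equal $e(\pm a\cdot\theta_nb+a\cdot y_1+b\cdot y_2)$, where $y_1,y_2$ are integer multiples of $\theta_np$.

The first type contributes $\beta_N$ to $6t_2$. When $p'=0$, the second type contributes $2\beta_N$. These are the terms subtracted in (18).

To bound the other terms, put $H(a,z)=\sum_bC(b)C(a+b)e(b\cdot z)$. By (3), $|H|\lesssim\langle a\rangle^{-1}$. One summation by parts gives
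$$\|z\|_{\mathbb T}\,|H(a,z)|\lesssim\sum_b\langle b\rangle^{-3}\langle a+b\rangle^{-2}\lesssim\langle a\rangle^{-3/2}.$$
After exchanging $a$ and $b$ if necessary, each remaining term has the form $\sum_a\zeta_aC(a)H(a,z_a)$ with $|\zeta_a|=1$. The contribution of $a\in S_M$, where $M\lesssim N$, is
$$\lesssim M^{-3}\sum_{a\in S_M}\min\big(1,\;M^{-1/2}/\|z_a\|_{\mathbb T}\big).\tag{22}$$

For the second type with $p'\ne0$, we have $z_a=\pm\theta_np$. By (20), the sum of (22) over $M$ is $O(\log2\langle p\rangle)$. For fixed $p$ its tails are uniformly small.

For the third type, $z_a=\pm\theta_na+y_2$. Call $a$ *resonant* if $\|z_a\|_{\mathbb T}\le M^{-1/4}$. By (19), two resonant points on a line parallel to $e_1$ are at distance $\gtrsim\min(R_*,M^{1/(4\gamma)})\gtrsim M^\eta$, for a fixed $\eta\in(0,1)$. So $S_M$ contains $O(M^{3-\eta})$ resonant points. Hence (22) is $O(M^{-\eta}+M^{-1/4})$, uniformly in $p$.

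The contribution of each fixed shell converges as $n\to\infty$. So the second sequence in (18) converges pointwise and is $O(\log2\langle p\rangle)$. It is therefore admissible. ∎

### Condition (2) holds almost everywhere

For $d_0=2$, condition (2) holds with every $\gamma>1$ for almost every $\theta_{12}$, by Borel–Cantelli. By Roth's theorem it also holds for every algebraic irrational $\theta_{12}$.

For $d_0=3$, write $\theta p=y\times p$, where we may take $y\in[0,1]^3$. Fix $\gamma>1$. Write $p=jq$ with $j\geq1$ and $q$ primitive. If $|y\times p-k|<|p|^{-\gamma}$ with $k\in\mathbb Z^3$, then $|k\cdot p|<1$. Hence $k\perp q$, and also $|k|\lesssim|p|$.

The lattice $\mathbb Z^3\cap q^\perp$ has covolume $|q|$ and covering radius $O(|q|)$. So there are $O(|p|^2/|q|)$ such $k$. Each confines $y$ to a tube of radius $|p|^{-\gamma-1}$. The exceptional set for $p$ thus has measure $O(j^{-2\gamma}|q|^{-1-2\gamma})$, which is summable over $j$ and $q$.

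So almost every $y$ has only finitely many exceptional $p$. None of them has $\theta p\in\mathbb Z^3$, since all its multiples would then be exceptional. This gives (2).
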